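# Infinitely many embedded hypersurfaces of any prescribed constant mean curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Sigma$ be a closed embedded minimal hypersurface whose Jacobi fields all come from Killing fields. For every $H>0$ and every large $N$, we construct a closed embedded hypersurface of constant mean curvature $H$ that doubles $\Sigma$ with exactly $N$ necks. No symmetry is assumed. Consequently every round sphere of dimension at least $3$ contains embedded hypersurfaces of any given constant mean curvature $H>0$ in infinitely many topological types. The same holds for an open dense set of metrics on any closed manifold of dimension $3$ to $7$. In particular, the twin bubble conjecture holds for these metrics.

## 1. Introduction

Mean curvature is the sum of the principal curvatures, with small balls having positive mean curvature. CMC stands for constant mean curvature.

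### Previous results

*Round spheres.* Butscher [B] constructs CMC hypersurfaces in $\mathbb S^{n+1}$ by symmetric gluing. His Main Theorem 4 joins two Clifford hypersurfaces by arms placed along the orbit of a suitable finite group. It applies to suitable values of $H$ and gives embedded examples when $H$ is large. Butscher and Pacard [BP] had treated small $H$.

Embedded rotational examples are studied by Perdomo [P] and Andrews–Li [AL]. Heller, Heller and Traizet [HHT] deform Lawson surfaces of high genus through embedded CMC surfaces, without prescribing $H$. Firester and Tsiamis [FT] obtain embedded examples for every $H\ge0$ from isoparametric foliations, with three hypersurfaces for each foliation.

*General closed manifolds of dimension $3$ to $7$.* Zhou and Zhu [ZZ] produce one almost embedded closed CMC hypersurface for each $H>0$. Zhou's twin bubble conjecture [Z] asks for two; it is recorded as a conjecture in [MZ] and, in 2026, in [T]. Dey [D] shows that the number of solutions tends to infinity as $H\to0$.

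For generic metrics, Mazurowski and Zhou [MZ] prove an alternative: either there are infinitely many solutions with mean curvature $H$, or there are infinitely many half-volume solutions with smaller mean curvature. Gaspar and Marx-Kuo [GM] obtain infinitely many solutions for certain prescribing functions, in the presence of a strictly stable minimal hypersurface. CMC doublings were constructed for small $H$, under additional hypotheses, by Pacard–Sun (see [M, Theorem 1]) and by Mazurowski [M].

### New results

Call a closed minimal hypersurface $\Sigma$ *nondegenerate modulo Killing fields* if each Jacobi field, viewed as a section of the normal bundle, is the normal part of a Killing field defined near $\Sigma$. This includes the case where there are no nonzero Jacobi fields.

Let $\tilde\Sigma\to\Sigma$ be the unit normal bundle, a double cover. A *doubling of $\Sigma$ with $N$ necks* is obtained from $\tilde\Sigma$ by removing the two discs above each of $N$ disjoint discs of $\Sigma$ and joining each pair by a tube. Its first Betti number is at least $N-1$.

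**Theorem A.** *Let $n\ge2$. Let $\Sigma$ be a closed connected embedded minimal hypersurface, one- or two-sided, in a smooth Riemannian manifold $(M^{n+1},g)$. Assume that $\Sigma$ is nondegenerate modulo Killing fields. For every $H>0$ there is $N_0$ such that, for every $N\ge N_0$, some domain in $M$ has as its boundary a smooth embedded doubling $S_N$ of $\Sigma$ with $N$ necks and constant mean curvature $H$. As $N\to\infty$, $S_N\to2\Sigma$ as varifolds.*

**Corollary B.** *For every $n\ge2$, every $H>0$ and all large $N$, the sphere $\mathbb S^{n+1}$ contains embedded doublings with $N$ necks and mean curvature $H$ of the equator and of each minimal Clifford hypersurface. In particular, for every $H>0$, the sphere $\mathbb S^3$ contains closed embedded surfaces of mean curvature $H$ of every sufficiently large genus.*

*Proof.* The Jacobi fields of the equator are the linear functions. Those of $\mathbb S^k(\sqrt{k/n})\times\mathbb S^{n-k}(\sqrt{1-k/n})$ are the bilinear functions. All are induced by rotations. A doubling of $\mathbb S^2$ with $N$ necks has genus $N-1$. ∎

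Thus embedded CMC doublings of Clifford hypersurfaces exist without the restrictions on $H$ and the symmetry conditions of [B, BP]. Unlike those of [B], our examples lie close to the minimal Clifford hypersurface.

**Corollary C.** *Let $M$ be a closed manifold with $3\le\dim M\le7$. There is a $C^\infty$-open dense set of metrics on $M$ for which, for every $H>0$, there are closed connected embedded hypersurfaces of constant mean curvature $H$ in infinitely many diffeomorphism types.*

*Proof.* Every metric has a closed embedded minimal hypersurface [Pi, SS]. For generic metrics it has no nonzero Jacobi field [W]. The existence of such a nondegenerate hypersurface is an open condition, by the implicit function theorem. Apply Theorem A. ∎

We do not settle the twin bubble conjecture for every metric.

### Method

We construct a thin slab around $\Sigma$ with $N$ catenoidal holes, whose flux balances the pressure $H$. In flat space the prototypes are doubly periodic CMC surfaces such as those of [R]. We first solve the equation up to Lagrange multipliers for a large set of neck positions. We then maximize $\text{Area}-H\,\text{Vol}$ over the positions and prove that the maximum is interior.

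Several ideas are borrowed.

- Matching catenoids to singular solutions on $\Sigma$ follows [BP, K].
- Chu and Stern [CS] interpret the matching conditions for minimal doublings through a Coulomb energy.
- The screening effect of many small holes is that of Cioranescu–Murat [CM].
- Optimizing a reduced energy over many separated points is as in [LNW].
- The forces are computed by the flux formula of [KKS].
- The separation argument adapts one of Lieb for Coulomb gases; see [RS].

## 2. Notation

Fix $\Sigma$ and $H$. Identify a tubular neighbourhood of $\Sigma$ with part of its normal bundle, so that locally $g=dz^2+g_z$. The words *even* and *odd* refer to the reflection $\iota:z\mapsto-z$, which need not be an isometry. Even functions on $\tilde\Sigma$ are functions on $\Sigma$, and odd functions are normal vector fields. Let $\Delta+V$ be the Jacobi operator and $\mathcal K$ its kernel on odd functions.

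Around a point of $\Sigma$ we use normal coordinates $x$, with $r=|x|$ and Euclidean Laplacian $\Delta_0$. Write $d\mathrm{vol}_g=J\,dx\,dz$. Since $\Sigma$ is minimal,
$$g_{jk}=\delta_{jk}+O(r^2+|z|),\quad \partial_xg_{jk}=O(r+|z|),\quad J=1+O(r^2+z^2),\quad \partial_zJ=O(|z|).\tag{1}$$
Fix a smooth cutoff $\chi$ with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

**Scales.** Let $\omega=|\mathbb S^{n-1}|$, and define $d,\sigma,\tau,G$ by
$$N\omega d^n=H|\Sigma|,\qquad d=\sigma^{n-1},\qquad \tau=\sigma^n,\qquad G=\tau^{1/2}.$$
Thus $\tau^{n-1}=d^n$ and $d\le G\le\sigma\to0$. The necks will have spacing about $d$ and waist about $\tau$. The half-thickness of the slab will be about
$$h=\tau\log(1/d)\quad(n=2),\qquad h=c_n\tau\quad(n\ge3),\qquad c_n=\int_1^\infty\frac{dy}{\sqrt{y^{2n-2}-1}}.$$
In both cases $d^2=o(h)$.

**Configurations.** Fix a large $K$ and a small $a\in(0,1)$, depending only on $\Sigma$ and $H$. They are specified in Section 6. Put
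$$\ell=K\sqrt h,\qquad N_*=K^{-1}(\ell/d)^n\to\infty,\qquad s=ad/100.$$
Let $\{x_k\}$ be a maximal $\ell$-separated subset of $\Sigma$. Define two sets of configurations $P=(p_1,\dots,p_N)\in\Sigma^N$.

- $P\in\mathcal P$ if all mutual distances are at least $ad$ and each closed ball $\bar B(x_k,\ell)$ contains at least $N_*$ of the points.
- $P\in\mathcal P'$ if all mutual distances exceed $ad/4$ and each open ball $B(x_k,2\ell)$ contains at least $N_*/2$ of the points.

Then $\mathcal P$ is compact, $\mathcal P'$ is open, and $\mathcal P\subset\mathcal P'$. For $P\in\mathcal P'$ the balls $B(p_i,10s)$ are disjoint. In each of them, $x$ and $r$ are centred at $p_i$. Throughout, $N$ is large and all estimates are uniform in $P\in\mathcal P'$.

The symbols $C,c,O,o$ have their usual meaning. We write $A\lesssim B$, or $A=\tilde O(B)$, if $|A|\le C_\eta\sigma^{-\eta}B$ for every $\eta>0$. For instance, $h\lesssim\tau$.

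**Weights.** Put
$$\rho=\max\{\tau,\min\{d,\operatorname{dist}(\cdot,P)\}\},\qquad \varpi=(d/\rho)^n,\qquad \gamma=G+(\tau/\rho)^{n-1}.$$
Then
$$1\le\varpi,\qquad \rho\varpi\le\gamma\le2G\varpi,\qquad \gamma^2\le4\tau\varpi,\qquad \rho\gamma\le2\tau,\qquad \int_\Sigma\gamma\lesssim G.\tag{2}$$
Let $|f|_k(X)$ be the scale-invariant $C^{k,1/2}$ norm of $f$ on the ball of radius $c\rho(X)$ about $X$. We write $f=O_k(\phi)$ if $|f|_k\lesssim\phi$. On $\Sigma$ or $\tilde\Sigma$,
$$\Delta y=O_0(1)\quad\Longrightarrow\quad \nabla y\lesssim1,\quad \nabla^2y=O_0(1).\tag{3}$$
Indeed, $W^{2,p}$ estimates bound $\nabla y$ in $C^{0,1-\eta}$ for every $\eta>0$. Subtract an affine function, apply Schauder estimates at scale $\rho$, and use $\rho\ge\sigma^n$.

## 3. A model problem on $\Sigma$

The Euclidean catenoid of waist radius $q^{1/(n-1)}$ is $\{|z|=F_q(r)\}$, where $F_q'=q(r^{2n-2}-q^2)^{-1/2}$. Set
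$$\Gamma=\log r,\quad \kappa(q)=q\log(2/q)\quad(n=2);\qquad \Gamma=-\frac{r^{2-n}}{n-2},\quad \kappa(q)=c_nq^{1/(n-1)}\quad(n\ge3).$$
Beyond twice the waist radius,
$$F_q=q\Gamma+\kappa(q)+O(q^3r^{4-3n}).\tag{4}$$
The remainder bound is preserved by $r\partial_r$ and $q\partial_q$.

Let $\beta(x)=s^{-n}\beta_0(x/s)$, where $\beta_0\ge0$ is a fixed smooth radial function of integral one supported in $B_{1/2}$. The function $\Gamma_s=\Gamma*\beta$ satisfies $\Delta_0\Gamma_s=\omega\beta$ and equals $\Gamma$ for $r\ge s/2$. For a function $y$ on $\Sigma$, define its average $\bar y$ and the densities $\beta_p$ by
$$\bar y(p)=\int_{T_p\Sigma}y(\exp_px)\beta(x)\,dx=\int_\Sigma y\beta_p.$$
Write $\beta_i=\beta_{p_i}$. Define
$$\Theta(q)=\kappa(q)+q\int\Gamma_s\beta-\frac H{2n}\int|x|^2\beta.$$

Direct substitution shows that $h^{-1}\Theta(d^ny)\to y^{1/(n-1)}$ in $C^1_{\rm loc}(0,\infty)$. We may therefore choose a diffeomorphism $Q:\mathbb R\to(0,\infty)$ with $Q'>0$ such that $Q(\Theta(q))=q$ for $q/d^n$ in intervals exhausting $(0,\infty)$ as $N\to\infty$. Then
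$$d^{-n}Q(hy)\to y^{n-1}\quad\text{in }C^1_{\rm loc}(0,\infty).\tag{5}$$

Let $\Phi'=Q$, and put
$$I_P(y)=\int_\Sigma\Big(\tfrac12|\nabla y|^2-Hy\Big)+\omega\sum_i\Phi(\bar y(p_i)),\qquad E_0(P)=\min_{H^1(\Sigma)}I_P.$$
The functional is strictly convex. It is coercive because $\Phi(m)-d^nm$ grows at least linearly as $m\to\pm\infty$. Its minimizer $u$ is smooth, depends smoothly on $P$, and satisfies
$$-\Delta u+\omega\sum_iq_i\beta_i=H,\qquad q_i=Q(m_i),\qquad m_i=\bar u(p_i).\tag{6}$$
Integration gives $\sum q_i=Nd^n$.

**Lemma 1.** *We have $ch\le u\le Ch$, $cd^n\le q_i\le Cd^n$, $m_i=\Theta(q_i)$, $|\nabla u|\le C\sqrt h$ and $\nabla^2u=O_0(1)$.*

*Proof.* Let $x_0$ maximize $u$, and put $y=u(x_0)-u\ge0$. Then
$$(-\Delta+\ell^{-2})y+H=\ell^{-2}y+\omega\sum q_i\beta_i.$$
The kernel of $(-\Delta+\ell^{-2})^{-1}$ is positive, has mass $\ell^2$, and is at least $c\ell^{2-n}$ within distance $4\ell$ of its pole. Apply this inverse and evaluate at $x_0$ to get
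$$\int_{B(x_0,4\ell)}\Big(\ell^{-2}y+\omega\sum q_i\beta_i\Big)\le C\ell^n.$$
The ball $B(x_0,3\ell)$ contains at least $c(\ell/d)^n$ points of $P$. The $\beta_i$ have disjoint supports and are bounded by $Cd^{-n}$. Hence some index has both $\bar y(p_i)\le C\ell^2$ and $q_i\le Cd^n$. By (5), $\max u=m_i+\bar y(p_i)\le Ch$. It follows that all $q_i\le Cd^n$ and that $|\Delta u|\le C$.

At a minimum point $x_*$ of $u$, equation (6) forces $x_*\in\operatorname{supp}\beta_i$ for some $i$ with $q_i\ge cd^n$. Thus $m_i\ge ch$. Harnack's inequality gives $u-u(x_*)\le Cd^2=o(h)$ on $B(x_*,2s)$, so $\min u\ge ch/2$.

The derivative bounds follow from (3) and the interpolation inequality
$$\|\nabla y\|_\infty\le C\big(h^{-1/2}\|y\|_\infty+h^{1/2}\|\Delta y\|_\infty\big).\tag{7}$$
∎

**Lemma 2.** *For $f=O_0(1)$ on $\Sigma$, the linear system*
$$-\Delta y+\omega\sum\dot q_i\beta_i=f,\qquad \bar y(p_i)=\Theta'(q_i)\dot q_i$$
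*has a unique solution. It satisfies $y\lesssim\tau$, $\nabla y\lesssim G$, $\nabla^2y=O_0(1)$ and $\dot q_i\lesssim d^n$.*

*Proof.* Substituting $\dot q_i=Q'(m_i)\bar y(p_i)$ gives a positive definite problem, so there is a unique solution. The numbers $Q'(m_i)$ are comparable to $d^n/h$. Put $b=\omega\sum Q'(m_i)\beta_i$, so that $0\le b\le C/h$. By (7) and $d=o(\sqrt h)$,
$$|(-\Delta+b)y|\le\|f\|_\infty+Cdh^{-1}\|\nabla y\|_\infty\le2\|f\|_\infty+o(1)h^{-1}\|y\|_\infty.$$
For a large constant $C'$, equation (6) gives $(-\Delta+b)(u+C'h)\ge H$. The maximum principle now yields $\|y\|_\infty\le Ch\|f\|_\infty$. The other bounds follow from (3) and (7). ∎

On $B(p_i,10s)$ define the regular part of $u$ and its gradient at the centre:
$$u_i=u-q_i\Gamma_s-\kappa(q_i),\qquad b_i=\nabla u_i(0).$$

**Lemma 3.** *We have*
$$u_i(0)\lesssim\tau^2,\quad |\nabla u_i|\le C\sqrt h,\quad \nabla^2u_i=O_0(1),\quad \Delta_0u_i+H=O_0(dG),$$
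*and*
$$\nabla_{p_i}E_0=\omega q_ib_i+\tilde O(d^n\tau\sigma).\tag{8}$$
*If $f$ in Lemma 2 vanishes on $B(p_i,s)$, then on that ball $y_i=y-\dot q_i(\Gamma_s+\kappa'(q_i))$ satisfies*
$$y_i(0)\lesssim\tau^2,\quad \nabla y_i\lesssim G,\quad \nabla^2y_i=O_0(1),\quad \Delta_0y_i=O_0(dG).$$

*Proof.* The derivative bounds follow from Lemmas 1 and 2, because $\Delta-\Delta_0=O(r^2)\nabla^2+O(r)\nabla$ and $\beta_i=(1+O(r^2))\beta$.

By the definition of $\Theta$, both $u_i+H|x|^2/2n$ and $y_i$ have zero $\beta$-average. On $B_s$, each differs from a harmonic function by a function of size $\tilde O(d^3G)$ with gradient $\tilde O(d^2G)$. Since $d^3G\le\tau^2$, the mean value property gives the bounds at $0$. It also gives $\int\beta\nabla u\,dx=b_i+\tilde O(d^2G)$.

Finally, $\nabla_{p_i}E_0=\omega q_i\nabla\bar u(p_i)$. Differentiating $\exp_px$ in $p$ gives $\nabla\bar u(p_i)=\int\beta\nabla u\,dx+\tilde O(d^2G)$. As $d^2G\le\tau\sigma$, this proves (8). ∎

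## 4. Gluing for a given configuration

### The initial hypersurface

Let $\mathcal C_i=\{|z|=F_{q_i}(r)\}$. Let $t$ be a fixed multiple of $\tau$, independent of $P$, such that all waist radii are at most $t/4$. Define
$$U=\begin{cases}F_{q_i}+(1-\chi(r/t))u_i,&q_i^{1/(n-1)}\le r\le s,\\[2pt] u+\sum_i\chi(r/s)\big(F_{q_i}-q_i\Gamma-\kappa(q_i)\big),&\text{outside }\bigcup B(p_i,s).\end{cases}$$
The two formulas agree near $r=s$.

We call the regions $r\le2t$ the *necks*. The complement of the regions $r<t$ forms the *sheets*, and the complement of the regions $r<s$ is the *far region*.

In the far region, $U=u+O_2(d^4)\ge ch$. For $t\le r\le s$ we have $|u_i|\le C\sqrt h\,r+o(\tau)=o(F_{q_i})$. When $n=2$, check this separately for $r\le d^{3/2}$ and for $r\ge d^{3/2}$, where $F_{q_i}\ge ch$. Thus $U\ge c\tau$ on the sheets, and
$$S^0=\{|z|=U\}$$
is a smooth embedded $\iota$-invariant doubling with $N$ necks.

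By vertical projection we identify the sheets with part of $\tilde\Sigma$, and $S^0\cap\{r\le10s\}$ with part of $\mathcal C_i$. We take derivatives on $\tilde\Sigma$ in the sheets and on $\mathcal C_i$ in the necks. The resulting norms below are uniformly equivalent on the overlap. On the sheets, $|\nabla U|\le C$ and
$$\begin{gathered}U=O_0(\tau),\qquad \nabla U=O_0(\gamma),\qquad \nabla^2U=O_0(\varpi),\\ \nabla(U-F_{q_i})=O_0(G),\qquad \nabla^2(U-F_{q_i})=O_0(1+G\varpi)\qquad(r\le10s).\end{gathered}\tag{9}$$

### The equations

Let $\nu_i$ be the Euclidean unit normal of $\mathcal C_i$ pointing out of $\{|z|<F_{q_i}\}$. Define a transverse field $T$ on $S^0$ by $T=\operatorname{sign}(z)\partial_z$ on the sheets and
$$T=\chi(2r/t)\nu_i+(1-\chi(2r/t))\operatorname{sign}(z)\partial_z\qquad(r\le t).$$

Given a function $w$ on $S^0$ and a normal field $v$ on $\Sigma$, displace each point $X=(x,z)$ to $X+wT+v(x)$, adding in the coordinates above. We use the norms
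$$\|w\|=\sup\Big(\frac{|w|}\tau+\frac{|\nabla w|}\gamma+\frac{|\nabla^2w|_0}\varpi\Big),\quad \|v\|=\sup\big(|v|+|\nabla v|+|\nabla^2v|_0\big),\quad \|f\|_*=\sup\frac{|f|_0}\varpi.$$
For $\|w\|+\|v\|\le c$, the result is an embedded hypersurface $S=\partial\Omega$ with outward normal $\nu$. Indeed, $wT$ is small at the scale of the necks and keeps the sheets apart, while adding $v$ is a diffeomorphism. The sheets have height $\phi=U+w+v$ over $\tilde\Sigma$. Locally we write them as $z=\pm\phi_\pm(x)$.

Fix a nonzero smooth function $\zeta_0\ge0$ supported in $(3,4)$. In coordinates centred at $p$, put
$$\zeta=\zeta_0(r/t)\,x/r,\qquad Z_p=\zeta/J,\qquad C_p(\Omega)=\int_\Omega Z_p\,d\mathrm{vol}_g\in T_p\Sigma.$$
Thus $C_{p_i}(\Omega)=\int\zeta\,(\phi_++\phi_-)\,dx$. Write $\zeta_i$ for $\zeta$ centred at $p_i$, and set
$$\mathfrak c_i(w)=\tau^{-n-1}\int\zeta_i(w_++w_-)\,dx.$$
For $\mu\in\mathcal K$, let $\psi_\mu(X)=h^{-1}\langle X,\mu(x)\rangle$, using the inner product of the normal bundle. On the sheets, $\psi_\mu=\phi\mu/h$.

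The unknown is $\xi=(w,v,\lambda,\mu)$, with $\lambda_i\in T_{p_i}\Sigma$ and $\mu\in\mathcal K$. Families indexed by $i$ carry the maximum norm. We solve $\mathcal F(\xi)=0$, where $\mathcal F=\mathcal H+\mathcal M$ and
$$\begin{aligned}\mathcal H(\xi)&=\Big(H_S-H-\tau^{-1}\sum\lambda_i\cdot Z_{p_i},\ \ \big(\tau^{-n-1}C_{p_i}(\Omega)\big)_i,\ \ 0\Big),\\ \mathcal M(\xi)&=\Big(-\psi_\mu|_S,\ \ 0,\ \ \big[\mathcal K\ni\mu'\mapsto\textstyle\int_\Omega\psi_{\mu'}\big]\Big).\end{aligned}$$
The first components are pulled back to $S^0$.

### Expansions

Let $L$ be the derivative of mean curvature with respect to $w$ at $S^0$, computed in the product metric $dz^2+g_0$. It preserves parity. Let $L_i$ be the corresponding Euclidean operator on the whole catenoid:
$$L_iw=-(\Delta_{\mathcal C_i}+|\mathrm{II}|^2)(\langle T,\nu_i\rangle w).$$
For $r\ge t$,
$$L_i=-\Delta_0+O_0\big((\tau/r)^{2n-2}\big)\nabla^2+O_0\big(r^{-1}(\tau/r)^{2n-2}\big)\nabla.\tag{10}$$
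On the whole catenoid, Hölder norms are taken at scale $r$.

**Lemma 4.** *In the norms above, $D\mathcal H$ and $D^2\mathcal H$ have size $\lesssim1$ where $\|w\|+\|v\|+|\lambda|\le c$. For $\|w\|,\|v\|,|\lambda|\lesssim1$, the following hold.*

*(a) The first component of $D\mathcal H(0)(w,0,\lambda)$ is $Lw-\tau^{-1}\sum\lambda_i\cdot\zeta_i+O_0(\tau\varpi)$.*

*(b) We have $Lw=L_iw+O_0(G\varpi)$ for $r\le10s$, and $Lw=-\Delta w+O_0(G)$ in the far region. On the sheets, both statements also hold for $v$.*

*(c) On the sheets, the odd part of the first component of $D\mathcal H(0)(0,v,0)$ is $Lv-Vv+O_0(G\varpi)$.*

*Proof.* The mean curvature of a graph over $\tilde\Sigma$ has the form
$$-\Delta\phi+B(x,\nabla\phi)\cdot\nabla^2\phi+\phi A(x,\phi,\nabla\phi)\cdot\nabla^2\phi-V\phi+R(x,\phi,\nabla\phi),\tag{11}$$
with smooth coefficients. The first two terms are the mean curvature in the product metric. Both $B$ and $R$ vanish to second order at $(\phi,\nabla\phi)=0$. The full coefficient of $\nabla^2\phi$ depends only on $g_{\pm\phi}$ and $d\phi$, so $A(x,0,\cdot)$ changes sign under $\iota$.

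Formulas (9) and (11) give the bounds for $D\mathcal H$ and $D^2\mathcal H$ on the sheets, since every term contains at most one Hessian. Also
$$L\dot\phi=-\Delta\dot\phi+B(x,\nabla U)\cdot\nabla^2\dot\phi+DB(x,\nabla U)[\nabla\dot\phi]\cdot\nabla^2U.$$
Together with (1), (2) and (9), this gives (b) on the sheets.

The derivative of (11) at $U$ is
$$L\dot\phi-V\dot\phi+\dot\phi A(x,0,\nabla U)\cdot\nabla^2U+O_0(\tau)\nabla^2\dot\phi+O_0(\tau\varpi+\gamma)\cdot(\dot\phi,\nabla\dot\phi).$$
For $\dot\phi=w$, all terms after the first are $O_0(\tau\varpi)$ by (2). For $\dot\phi=v$, the third term is even and the last two are $O_0(G\varpi)$. Since $J=1+O_0(\tau)$ on the support of $\zeta_i$, this proves (a) and (c) on the sheets.

On a neck, $\varpi$ is comparable to $\tau^{-1}$. Translate by $-v(p_i)$ and rescale by $\tau^{-1}$. The immersion and the metric become
$$\hat X+\tau^{-1}wT+\tau^{-1}\big(v-v(p_i)\big)\partial_z,\qquad d\hat z^2+g_{jk}\big(\tau\hat x,v(p_i)+\tau\hat z\big)d\hat x^jd\hat x^k.\tag{12}$$
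Both depend smoothly on $(w,v)$, with bounded derivatives. At $w=v=0$, the immersion is within $\tilde O(G)$ of a catenoid piece belonging to a compact family, and the metric is within $O(\tau)$ of the Euclidean one. All assertions on the necks follow. ∎

### The catenoid

**Lemma 5.** *There is a linear solution operator $(f,c)\mapsto(w,\lambda)$ for*
$$L_iw-\tau^{-1}\lambda\cdot\zeta_i=f\quad\text{on }\mathcal C_i,\qquad \mathfrak c_i(w)=c,$$
*which commutes with $O(n)$ and $\iota$. For $c\lesssim1$ it has the following properties.*

*(i) If $f=O_0(\tau^{-1}(\tau/r)^n)$, then $\lambda\lesssim1$ and $w=O_2(\tau(\tau/r)^{n-2})$ for $r\le10s$.*

*(ii) If $f=O_0(\tau^{-1}(\tau/r)^{n+1})$ and $f$ changes sign under $x\mapsto-x$, then $w=O_2(\tau(\tau/r)^{n-1})$ for $r\le10s$.*

*Proof.* Rescale to waist radius one. The rescaled $t$ stays in a compact range.

We use the standard weighted Fredholm theorem [LM, Ma]. If $\delta\notin\{k,\,2-n-k:k=0,1,\dots\}$, then the Jacobi operator
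$$r^\delta C^{2,1/2}\longrightarrow r^{\delta-2}C^{0,1/2}$$
between scale-invariant Hölder spaces is Fredholm. Its range is the $L^2$-annihilator of the Jacobi fields that are $O(r^{2-n-\delta})$.

For $0<\eta<1$, the Jacobi fields that are $O(r^{1-\eta})$ are spanned by the $n$ horizontal translations, the vertical translation and the dilation. To see this, separate variables. Mode $0$ is spanned by the last two fields. Mode $1$ is spanned by the horizontal translations, whose radial profile is $r^{1-n}>0$, and by the rotations, which grow linearly. In higher modes, a sublinear solution is $O(r^{-n})$ at both ends. The quotient of its radial profile by $r^{1-n}$ then vanishes by the maximum principle. Within this span, only the horizontal translations decay at both ends.

For (i), take $\delta=2-n+\eta$. The components of $\zeta_i$ pair nondegenerately with the horizontal translations. Hence there is a unique $\lambda$ for which the equation is solvable. Adding a unique horizontal translation achieves $\mathfrak c_i(w)=c$. When $n=2$, also require $w$ to be orthogonal to the two fields of mode $0$ on a fixed invariant compact piece. The solution is then unique and independent of $\eta$. Since $r/\tau\le\sigma^{-1}$ for $r\le10s$, this proves (i).

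For (ii), take $\delta=1-n+\eta$. The two additional obstructions have mode $0$ and vanish by symmetry. ∎

### Solving the equations

Put $\varepsilon=G\sigma^{1/2}$. For a value $\mathbf f=(f,c,k)$ of $\mathcal F$, define
$$[\![\mathbf f]\!]=\varepsilon^{-1}\big(\|f^{\rm even}\|_*+|c|\big)+\tau^{-1}\big(\|f^{\rm odd}\|_*+|k|\big).$$
The choice of $\varepsilon$ gives
$$\tau/\varepsilon\le\sigma^{1/2},\qquad G\varepsilon/\tau=\sigma^{1/2}.\tag{13}$$

**Lemma 6.** *There is $\xi_0=(w_0,0,\lambda_0,0)$ with $w_0=O_2(G\tau(\tau/\rho)^{n-1})$, $\lambda_0\lesssim G$ and $[\![\mathcal F(\xi_0)]\!]\lesssim1$.*

*Proof.* Let $l_i=(1-\chi(r/t))\,b_i\cdot x$, an even function on $\mathcal C_i$. By (10),
$$L_il_i=O_0\big(G\tau^{-1}(\tau/r)^{2n-1}\big).$$
We claim that
$$H_{S^0}-H=\sum_i\chi(r/s)L_il_i+O_0(\tau\varpi),\qquad \mathfrak c_i(U)=\mathfrak c_i(l_i)+\tilde O(\tau).\tag{14}$$

For $r\le4t$, Lemma 3 gives $U-F_{q_i}=l_i+O_2(\tau^2)$. This proves the second formula. The first follows there by Taylor expansion after rescaling, since $G^2=\tau$.

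For $2t\le r\le s$, the last three terms of (11) are $O_0(\tau\varpi)$. So is the error made in replacing $g_0$ by the Euclidean metric. Since the graph of $F=F_{q_i}$ is minimal, what remains is
$$-\Delta_0u_i+\big(B(\nabla F+\nabla u_i)-B(\nabla F)\big)\cdot\nabla^2F+B(\nabla U)\cdot\nabla^2u_i.$$
As $\nabla u_i=b_i+O_0(r)$, this equals
$$H+L_i(b_i\cdot x)+O_0\big(dG+(r\gamma+G^2)\varpi+\gamma^2\big).$$
The error is $O_0(\tau\varpi)$ by (2).

In the far region, (6) and (11) give $H_{S^0}-H=O_0(\tau)$. There we also have $\chi(r/s)L_il_i=O_0(Gd)$, and $Gd\le\tau$. This proves (14).

Since $2n-1\ge n+1$, Lemma 5(ii) applies to $(-L_il_i,-\mathfrak c_i(l_i))$, with an extra factor $G$. Let $(w_i,\lambda_{0,i})$ be the solution, and put $w_0=\sum\chi(r/s)w_i$. The cutoff produces an even error $O_0(G\tau/d)=O_0(G\sigma)$, and $G\sigma\le\varepsilon$. By Lemma 4 and $\|w_0\|\lesssim G$, all other errors in $\mathcal H(\xi_0)$ have norm $\lesssim\tau$. Finally, $\mathcal M(\xi_0)$ has only a third component, which is $\lesssim|\Omega|\lesssim\tau$. ∎

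Put $U_*=(1-\sum_i\chi(r/t))U/h$, extended by zero over the holes. This function is even, nonnegative and $O_0(1)$, and it is at least $c$ in the far region. Hence
$$\langle v,v'\rangle_*=\int_{\tilde\Sigma}U_*vv'$$
is uniformly positive definite on the fixed finite-dimensional space $\mathcal K$. Define
$$\mathcal M_0\xi=(-U_*\mu,\ 0,\ \langle v,\cdot\rangle_*).$$

**Lemma 7.** *There is a linear map $\mathcal R:\mathbf f\mapsto(w,v,\lambda,\mu)$ such that, for $[\![\mathbf f]\!]\le1$,*
$$\|w\|+|\lambda|\lesssim\varepsilon,\qquad \|v\|+|\mu|\lesssim\tau,\qquad [\![(D\mathcal H(0)+\mathcal M_0)\mathcal R\mathbf f-\mathbf f]\!]\lesssim\sigma^{1/2}.$$

*Proof.* Regard $c$ as even data and $k$ as odd data, and treat the two parities separately. For data with $\|f\|_*+|c|+|k|\le1$, we construct an approximate solution of norm $\lesssim1$ with the following errors.

| Data | Even error | Odd error |
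|---|---|---|
| even | $\lesssim G$ | $\lesssim\tau$ |
| odd | $\lesssim1$ | $\lesssim\sigma$ |

By (13), these bounds prove the lemma.

*Step 1: the necks.* Apply Lemma 5(i) to $(\chi(r/s)f,c_i)$, obtaining $(w_i,\lambda_i)$. Put $w'=\sum\chi(r/2s)w_i$. It has the parity of the data and satisfies $\|w'\|\lesssim1$ and $\mathfrak c_i(w')=c_i$. For odd data, $\lambda=0$. By Lemma 4(b),
$$Lw'-\tau^{-1}\sum\lambda_i\cdot\zeta_i=f-f'+O_0(G\varpi),$$
where
$$f'=\Big(1-\sum\chi(r/s)\Big)f-\sum[L_i,\chi(r/2s)]w_i.$$
The function $f'$ has the same parity as $f$, is $O_0(1)$, and is supported in the far region. It remains to solve for the data $(f',0,k)$.

*Step 2: even data.* Apply Lemma 2 to $f'$, and let $y_i$ be as in Lemma 3. Let $j_i$ be the solution of $L_ij_i=0$ obtained by varying $q$ at $q_i$. It is even and rotationally invariant, and equals $\partial_qF_q$ for $r\ge t$. Define
$$w''=\begin{cases}\dot q_ij_i+(1-\chi(r/t))y_i,&r\le s,\\[2pt] y+\sum\chi(r/s)\dot q_i\big(j_i-\Gamma-\kappa'(q_i)\big),&\text{in the far region}.\end{cases}$$
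The formulas agree near $r=s$. We have $\|w''\|\lesssim1$ and $\mathfrak c_i(w'')\lesssim G$.

For $r\le s$, Lemma 3 and (10) give $L_iw''=O_0(G\varpi)$. In the far region, $w''=y+O_2(d^4)$ and $-\Delta y=f'$. Hence $Lw''=f'+O_0(G\varpi)$ everywhere. Take $w=w'+w''$ and $v=\mu=0$. Since $L$ preserves parity, Lemma 4(a) gives the first row of the table.

*Step 3: odd data.* Solve
$$-(\Delta+V)v-U_*\mu=f',\qquad \langle v,\cdot\rangle_*=k\ \text{ on }\mathcal K.$$
The Fredholm alternative determines $\mu$, and the second equation determines the component of $v$ in $\mathcal K$. Elliptic estimates and (3) give $\|v\|+|\mu|\lesssim1$.

Near $p_i$, write this normal field as $v(x)\partial_z$, and let $v_i=v(p_i)+\nabla v(p_i)\cdot x$. On $\mathcal C_i$ define the odd function
$$w_i^{\rm rot}=-z\,\frac{\langle\nabla v(p_i),\nu_i\rangle}{\langle T,\nu_i\rangle}.$$
It is $O_2(\tau(\tau/r)^{n-1})$ for $r\le10s$. The field $v_i\partial_z+w_i^{\rm rot}T$ has the same normal component as the Euclidean Killing field $v_i\partial_z-z\nabla v(p_i)$. Put $w''=\sum\chi(r/s)w_i^{\rm rot}$.

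For $t\le r\le s$, it follows that $L_i(v+w'')=L_i(v-v_i)$. Since $\nabla(v-v_i)=O_0(r)$, formula (10) shows that this is $-\Delta v+O_0(G\varpi)$. In the far region, $w''=O_2(\tau d)$ contributes $O_0(\sigma)$. By Lemma 4, the odd part of the first component of $D\mathcal H(0)(w'',v,0)$ is therefore
$$-(\Delta+V)v+O_0(\sigma\varpi)$$
on the sheets.

On a neck use (12). Up to $\tilde O(G)$, the variation of the immersion is a rotation plus a tangential field along a catenoid. Up to $\tilde O(\tau)$, the variation of the metric is the constant tensor $v(p_i)\partial_zg_{jk}(0,0)\,d\hat x^jd\hat x^k$. This tensor is $\iota$-invariant, so it produces an even variation of mean curvature. Thus the odd error on the neck is $O_0(G\varpi)$.

Take $w=w'+w''$. The even error is $\lesssim1$ by Lemma 4. This gives the second row. ∎

**Proposition 8.** *For each $P\in\mathcal P'$ there is a solution of $\mathcal F=0$ with*
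$$\|w-w_0\|\lesssim G\sigma^{1/2},\qquad |\lambda|\lesssim G,\qquad \|v\|+|\mu|\lesssim\tau.\tag{15}$$
*The hypersurface $S_P=\partial\Omega_P$ is smooth and embedded, and it depends smoothly on $P$.*

*Proof.* Consider the map
$$\mathbf f\longmapsto\mathbf f-\mathcal F(\xi_0+\mathcal R\mathbf f)$$
on the ball of radius $1+2\sup_P[\![\mathcal F(\xi_0)]\!]\lesssim1$. On this ball, $\xi=\xi_0+\mathcal R\mathbf f$ satisfies (15), and in particular $\|w\|\lesssim G$. Let $\dot\xi=\mathcal R\dot{\mathbf f}$ with $[\![\dot{\mathbf f}]\!]\le1$. By Lemma 4 and (13),
$$[\![(D\mathcal H(\xi)-D\mathcal H(0))\dot\xi]\!]\lesssim G\varepsilon/\tau=\sigma^{1/2}.$$

We claim the same bound for $(D\mathcal M(\xi)-\mathcal M_0)\dot\xi$. Outside the necks, its first component is
$$-h^{-1}(w\dot\mu+\dot w\mu)-h^{-1}(v\dot\mu+\dot v\mu).$$
The first term is $O_0(G\tau)$. The second is even and $O_0(\tau)$. On the necks, the first component is $O_0(\tau)=O_0(\tau^2\varpi)$.

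The necks have total area $O(N\tau^n)=O(\tau)$. So the third component of $D\mathcal M(\xi)\dot\xi$, evaluated at a unit vector $\mu'\in\mathcal K$, is
$$h^{-1}\int_{\rm sheets}(U+w+v)\mu'(\dot w+\dot v)+\tilde O(\tau^2)=\langle\dot v,\mu'\rangle_*+\tilde O(G\tau).$$
Here the odd function $v\mu'\dot v$ integrates to zero. The claim now follows from (13).

By Lemma 7, our map has Lipschitz constant $\lesssim\sigma^{1/2}$. It is therefore a contraction of the ball, and its fixed point gives a solution. The hypersurface $S_P$ is smooth by elliptic regularity.

The Picard iterates starting at $0$ are smooth and depend continuously on $P$, as do $S^0$ and all the solution operators used above. They converge uniformly in $P$. Hence $(S_P,\lambda,\mu)$ depends continuously on $P$.

At the solution, $D\mathcal F\circ\mathcal R$ is invertible, so $D\mathcal F$ is onto. Tangential displacements do not contribute to $D\mathcal F$ at a solution. Thus the linearization in terms of normal graphs over $S_P$,
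$$C^{2,1/2}(S_P)\times\mathbb R^{nN}\times\mathcal K\longrightarrow C^{0,1/2}(S_P)\times\mathbb R^{nN}\times\mathcal K^*,$$
is onto. It has index zero, so it is invertible. The implicit function theorem gives a locally unique smooth branch of solutions. By continuity, this branch is ours. ∎

## 5. The force on a neck

Define the smooth function $E(P)=|S_P|-H|\Omega_P|$ on $\mathcal P'$.

**Proposition 9.** *If $P$ is a critical point of $E$, then $S_P$ has constant mean curvature $H$. Moreover, throughout $\mathcal P'$,*
$$|\nabla_{p_i}(E-2E_0)|\lesssim d^n\tau\sigma^{1/2}.\tag{16}$$

*Proof.* Move $p_i$ in the direction of a unit vector $e$. We have
$$H_S-H=\tau^{-1}\sum_j\lambda_j\cdot Z_{p_j}+\psi_\mu.$$
Combine the first variation formula with the derivatives of the identities $C_{p_j}(\Omega_P)=0$ and $\int_{\Omega_P}\psi_{\mu'}=0$. This gives
$$\partial_eE=-\tau^{-1}\lambda_i\cdot\nabla_eC_p(\Omega)\big|_{p=p_i},$$
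where $\Omega$ is held fixed on the right. Differentiating $\exp_px$ in $p$ yields
$$\partial_eE=-\tau^{-1}\lambda_i\cdot\Big(\int\zeta_i\,\partial_e(\phi_++\phi_-)\,dx+O(\tau^{n+2})\Big).\tag{17}$$

*Critical points.* On the support of $\zeta_i$ we have $\nabla\phi_\pm=\nabla F_{q_i}+\tilde O(G)$. The bracket in (17) is therefore $\tau^n(\alpha_ie+o(1))$ with $\alpha_i\ge c$. At a critical point, all $\lambda_i$ vanish.

Now let $Y$ be a Killing field with normal part $\mu$, chosen linearly in $\mu$. Its flow preserves area and volume, so
$$0=\int_S(H_S-H)\langle Y,\nu\rangle=\int_S\psi_\mu\langle Y,\nu\rangle=\langle\mu,\mu\rangle_*+\tilde O(G)|\mu|^2.$$
For the last equality, use $\langle Y,\nu\rangle=\mu+\tilde O(\gamma)|\mu|$ on the sheets, the bounds (2) and (15), and the oddness of $v\mu^2$. Hence $\mu=0$ and $H_S=H$.

*The estimate.* Put $r_*=(s/d)\,\tau G^{-1/(n-1)}$. Then $4t<r_*\le s$, and $r_*^{n-1}$ is comparable to $d^n/G$. Let $S_*=S_P\cap\{r\le r_*\}$, and let $X=J^{-1}\partial_e$, which is divergence free.

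On the sheets, $\langle X,\nu\rangle\,dA=-\partial_e\phi_\pm\,dx$. By (1) and (17),
$$\partial_eE=\int_{S_*}(H_S-H-\psi_\mu)\langle X,\nu\rangle+\tilde O(d^n\tau^2).$$
Apply the divergence theorem on $S_*$ and on $\Omega_P\cap\{r\le r_*\}$. With $\hat x=x/r$ and $W^2=1+g^{jk}\partial_j\phi\,\partial_k\phi$, the integral becomes
$$\int_{S_*}\big(\operatorname{div}_SX-\psi_\mu\langle X,\nu\rangle\big)+\sum_{\phi=\phi_\pm}\int_{r=r_*}\Big(\frac{\partial_e\phi\;g^{jk}\partial_j\phi\,\hat x_k}{W}+(H\phi-W)\,e\cdot\hat x\Big).\tag{18}$$
The boundary integrals use Euclidean measure.

On $S_*$ we have $|z|\lesssim\tau$, and the horizontal part of $\nu$ is $\lesssim\gamma\lesssim(\tau/r)^{n-1}$. By (1) and (2),
$$\operatorname{div}_SX=-\tfrac12J^{-1}\partial_eg_{jk}\nu^j\nu^k-\nu(J^{-1})\langle\partial_e,\nu\rangle\lesssim r\gamma^2+\tau\gamma\lesssim\tau\gamma.$$
Also $\psi_\mu\langle X,\nu\rangle\lesssim\tau\gamma$. The first integral in (18) is thus $\lesssim d^n\tau r_*\le d^n\tau\sigma$.

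On $r=r_*$ we have $\nabla\phi_\pm\lesssim G$ and $g^{jk}=\delta^{jk}+\tilde O(\tau)$. Since $\int e\cdot\hat x=0$, each boundary integral in (18) equals
$$\mathfrak F(\phi)=\int_{r=r_*}\Big(\partial_e\phi\,\partial_r\phi+\big(H\phi-\tfrac12|\nabla\phi|^2\big)e\cdot\hat x\Big),$$
computed in the Euclidean metric, up to an error $\lesssim r_*^{n-1}G^4\lesssim d^n\tau\sigma$.

Put $\phi^0=q_i\Gamma+\kappa(q_i)+u_i$, and write $\phi_\pm=\phi^0\pm v+f_\pm$. By (4), Lemma 6 and (15), on $r=r_*$,
$$|\nabla f_\pm|\lesssim G^3+G(\tau/r_*)^n+G^2\sigma^{1/2}\lesssim\tau\sigma^{1/2}.$$
Here we used $G^{1/(n-1)}\le\sigma^{1/2}$. The functional $\mathfrak F$ is a polynomial of degree two and is unchanged by adding constants. In its expansion about $\phi^0$, the terms $\pm D\mathfrak F(\phi^0)v$ cancel between the sheets. Therefore
$$\mathfrak F(\phi_+)+\mathfrak F(\phi_-)-2\mathfrak F(\phi^0)\lesssim r_*^{n-1}\big((G+r_*)\tau\sigma^{1/2}+\tau^2\big)\lesssim d^n\tau\sigma^{1/2}.$$

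Finally, $\mathfrak F(\phi^0)$ is the flux of a vector field whose divergence away from $0$ is $\partial_e\phi^0\,(\Delta_0u_i+H)$. Its flux through a sphere shrinking to $0$ tends to $\omega q_i\,b_i\cdot e$. By Lemma 3,
$$\mathfrak F(\phi^0)=\omega q_i\,b_i\cdot e+\tilde O(dG\,d^nr_*).$$
Thus $\partial_eE=2\omega q_i\,b_i\cdot e+\tilde O(d^n\tau\sigma^{1/2})$. Comparison with (8) proves (16). ∎

## 6. Choosing the configuration

Fix $a\in(0,1)$ so small that $2H(4a)^n\le3^{-n}$. We impose three lower bounds on $K$ below, each depending only on $\Sigma$ and $H$.

The set $\mathcal P$ is nonempty. Indeed, for a large constant $A=A(\Sigma,H)$, a maximal $Ad$-separated set has at most $N$ points. It has at least $c(\ell/Ad)^n$ points in each $B(x_k,\ell)$, which exceeds $N_*$ if $K$ is large. Since $N$ balls of radius $ad$ cannot cover $\Sigma$, we can add points, keeping the separation $ad$, until there are $N$.

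**Let $P$ maximize $E$ on $\mathcal P$.** We show that $P$ lies in the interior of $\mathcal P$.

### Moving one point

Let $\mathcal G$ be the Green function of $-\Delta$ on $\Sigma$ with zero mean. Put
$$\bar{\mathcal G}(x,x')=\iint\mathcal G\,\beta_x\otimes\beta_{x'},\qquad D(x,x')=\bar{\mathcal G}(x,x)-2\bar{\mathcal G}(x,x')+\bar{\mathcal G}(x',x'),$$
and
$$W_i(x)=\bar u(x)-\tfrac12\omega q_iD(p_i,x).$$

Recall that $\mathcal G+\Gamma(\operatorname{dist})/\omega$ is continuous if $n=2$, and is $o(\operatorname{dist}^{2-n})$ near the diagonal if $n\ge3$. Hence
$$q_i\,|\bar{\mathcal G}(x,x)-\bar{\mathcal G}(x',x')|=o(d^2)\qquad\text{if }\operatorname{dist}(x,x')\le6d.\tag{19}$$
For $n\ge3$ we also get $q_iD\le Cd^2=o(h)$. For $n=2$ we get $\frac12\omega q_iD\le q_i\log(1/d)+Cd^2=m_i+o(h)$. In both cases,
$$W_i(p_i)=m_i,\qquad W_i\ge\bar u-m_i-o(h).\tag{20}$$

Call $p_i$ *removable* if each $\bar B(x_k,\ell)$ still contains at least $N_*$ points after $p_i$ is deleted. Put $\theta=\tau\sigma^{1/4}$, so that $\theta=o(h)$ and $\theta=o(d)$.

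**Lemma 10.** *If $p_i$ is removable and $x$ has distance at least $ad$ from all $p_j$ with $j\ne i$, then*
$$W_i(x)-\theta\operatorname{dist}(p_i,x)\le W_i(p_i).$$

*Proof.* Let $P'\in\mathcal P$ be obtained by replacing $p_i$ with $x$. By the convexity of $\Phi$ and (6), for every $y\in H^1(\Sigma)$,
$$I_{P'}(u+y)-I_P(u)\ge\tfrac12\int|\nabla y|^2+\omega q_i\big(\bar u(x)-\bar u(p_i)+\bar y(x)-\bar y(p_i)\big).$$
Minimizing the right side over $y$ gives
$$E_0(P')-E_0(P)\ge\omega q_i\big(W_i(x)-W_i(p_i)\big).$$

Join $p_i$ to $x$ by a minimizing geodesic, with detours around the disjoint balls $B(p_j,ad/3)$, $j\ne i$. This path has length at most $C\operatorname{dist}(p_i,x)$, and the configurations along it lie in $\mathcal P'$. Integrating (16) and using $q_i\ge cd^n$ gives
$$0\ge E(P')-E(P)\ge2\omega q_i\big(W_i(x)-W_i(p_i)-\theta\operatorname{dist}(p_i,x)\big).$$
∎

**Lemma 11.** *Suppose that $q_j\ge3^{-n}d^n$, and that $y$ satisfies $\Delta y=O_0(1)$ and $\Delta y\ge\omega q_j\beta_j-H$ on $\Sigma$. Then for each $x\in\bar B(p_j,2ad)$ there is $x'\in\partial B(p_j,4ad)$ with*
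$$\bar y(x')\ge\bar y(x)+4Ha^2d^2.$$

*Proof.* Put $R=4ad$, so that $q_j\ge2HR^n$. Work in normal coordinates at $p_j$. By (3), we have $\Delta_0y\ge\omega q_j\beta-2H$ on $B_{2R}$ and $\bar y=y*\beta+\tilde O(d^3)$ on $\bar B_R$. The function
$$y*\beta-q_j\Gamma_s*\beta+Hr^2/n$$
is therefore subharmonic on $B_R$, and it attains its maximum at some $x'\in\partial B_R$.

The function $\Gamma_s*\beta$ is radially nondecreasing and equals $\Gamma$ for $r\ge s$. Hence
$$(y*\beta)(x')-(y*\beta)(x)\ge q_j\big(\Gamma(R)-\Gamma(R/2)\big)-\frac{HR^2}n\ge\frac{q_jR^{2-n}}2-\frac{HR^2}2\ge\frac{HR^2}2.$$
Since $HR^2/2=8Ha^2d^2$, the lemma follows. ∎

### The maximum is interior

**Step 1: the maximum of $\bar u$ is attained away from $P$.** Let $x^*$ maximize $\bar u$. Some $q_i$ is at least $d^n$, so $\bar u(x^*)\ge(1-o(1))h$ by (5).

Suppose that $\operatorname{dist}(x^*,p_j)\le2ad$. Then $m_j\ge\bar u(x^*)-Cd\sqrt h\ge(1-o(1))h$, and so $q_j\ge(1-o(1))d^n$. Lemma 11 with $y=u$ contradicts the maximality of $x^*$.

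Thus $x^*$ has distance more than $2ad$ from $P$. Lemma 10 and (20) now give
$$\max\bar u\le2m_i+o(h)\qquad\text{for every removable }p_i.\tag{21}$$

**Step 2: an upper bound independent of $K$ and $a$.** A point that is not removable lies in a ball $\bar B(x_k,\ell)$ containing fewer than $N_*+1$ points. There are at most $C(\Sigma)\ell^{-n}(N_*+1)$ such points, which is less than $N/2$ if $K$ is large. Also, fewer than $N/2$ points have $q_i>2d^n$.

Hence some removable point has $q_i\le2d^n$, and thus $m_i\le(2+o(1))h$. By (21), Lemma 1 and (5),
$$0<u\le5h,\qquad q_j\le6^{n-1}d^n\quad\text{for all }j.$$

**Step 3: the density constraints are inactive.** Choose a cutoff $0\le\varphi\le1$ supported in $B(x_k,\ell/2)$ with $\int\varphi\ge c_0\ell^n$ and $\int|\Delta\varphi|\le C_0\ell^{n-2}$. The constants $c_0,C_0$ depend only on $\Sigma$. Testing (6) against $\varphi$ gives
$$Hc_0\ell^n\le5C_0K^{-2}\ell^n+6^{n-1}\omega d^n\,\#\big(P\cap B(x_k,\ell)\big).$$
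If $K$ is large, each open ball $B(x_k,\ell)$ therefore contains at least $2N_*$ points.

In particular, every point is removable. By (21), all $m_i\ge(\frac12-o(1))h$. Hence all $q_i\ge3^{-n}d^n$.

**Step 4: the separation constraints are inactive.** Fix $i$, and put $y=u+\omega q_i\,\mathcal G\beta_i$, where $\mathcal G\beta_i$ is the Green potential of $\beta_i$. Then
$$\Delta y=\omega\sum_{j\ne i}q_j\beta_j-H+\frac{\omega q_i}{|\Sigma|},\qquad W_i(x)=\bar y(x)-\tfrac12\omega q_i\bar{\mathcal G}(x,x)+\text{const}.$$
Lemma 11 applies to $y$ at every $p_j$ with $j\ne i$. By (19) and $\theta=o(d)$, it shows that every maximum point of
$$x\longmapsto W_i(x)-\theta\operatorname{dist}(p_i,x)$$
has distance more than $2ad$ from all these $p_j$.

Lemma 10 therefore applies to such a maximum point, and it shows that $p_i$ is itself a maximum point. Hence $\operatorname{dist}(p_i,p_j)>2ad$ for all $j\ne i$.

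### Proof of Theorem A

By Steps 3 and 4, $P$ is an interior point of $\mathcal P$. It is thus a critical point of $E$. By Propositions 8 and 9, $S_N=S_P$ is a smooth embedded doubling of $\Sigma$ with $N$ necks, it bounds $\Omega_P$, and it has constant mean curvature $H$.

The necks have total area $O(\tau)$. The sheets have height $\lesssim\tau$ and bounded slope, and the slope is $\lesssim\gamma$, where $\int\gamma\lesssim G\to0$. Hence $S_N\to2\Sigma$ as varifolds. ∎
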